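\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

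\title[Transversal Furstenberg configurations]{The sharp bound for transversal Furstenberg configurations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<s\le 1$ and $0\le u\le n-1$. Consider a measure on incident point-line pairs in $\R^n$ such that each line carries an $s$-dimensional set of points, and each point lies on a $u$-dimensional family of lines spanning $\R^n$. We prove that the points have Hausdorff dimension at least
\[ ns+\lfloor u\rfloor(1-s)+\min\{u-\lfloor u\rfloor,1-s\}, \]
and that this is sharp for all $n,s,u$. For $u\le 1-s$ the bound is $ns+u$, the continuum analogue of the Szemer\'edi--Trotter and Guth--Katz theorems in every dimension.

We prove the same bound for $\delta$-tubes, and extend the exponent $ns+u$ to the full range $u\le(n-1)(1-s)$ when the directions at each point are regular and do not concentrate in convex sets. For such configurations this gives the exponent predicted by the Furstenberg set conjecture in $\R^n$. Another consequence is a higher dimensional $ABC$ sum-product theorem.
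\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the incidence theory of fractal families of lines in $\R^n$. We discuss first Furstenberg sets, and then projections of product sets.

\subsection{Furstenberg sets}
A set $K\subset\R^n$ is a \emph{Furstenberg $s$-set} if, in every direction, some line meets $K$ in a set of Hausdorff dimension at least $s$. In the plane, Wolff \cite{Wo} proved that $\Hd K\ge\max\{s+\frac12,2s\}$. Small improvements were found by Bourgain \cite{Bo} for $s=\frac12$, and by Orponen \cite{Or} for $\frac12<s<1$ and packing dimension. The sharp bound $(1+3s)/2$ is due to Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS}. In higher dimensions one expects the following, see \cite{Zh,WW}.

\begin{conjecture}\label{conj}
Furstenberg $s$-sets in $\R^n$, $0<s\le1$, have Hausdorff dimension at least $\frac{n-1}{2}+\frac{n+1}{2}s$.
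\end{conjecture}

The case $s=1$ contains the Kakeya conjecture, proved for $n=3$ by Wang and Zahl \cite{WZ}. For $s<1$, Kakeya estimates fall short: the three-dimensional maximal estimate announced in \cite{OAI} gives $3s$, whereas the conjectured value is $1+2s$. Sharp higher dimensional results are known for hyperplanes \cite{CS,Ni}, and under a spread-outness hypothesis which excludes the lattice examples \cite{OS2,CSWZ}.

To see what is missing, suppose that $\delta^{1-n}$ tubes of width $\delta$ each contain $\delta^{-s}$ points of a set $P$, and that each point lies in $\delta^{-u}$ tubes. By double counting, the exponent in Conjecture \ref{conj} is equivalent to
\begin{equation}\label{GK} |P|\gtrsim\delta^{-ns-u}. \end{equation}
For finite configurations with $k$ points on each line and $r$ lines through each point, the analogue is $|P|\gtrsim rk^n$. This is the Szemer\'edi--Trotter theorem if $n=2$. Under non-degeneracy hypotheses it is due to Guth and Katz \cite{GK} if $n=3$; see \cite{Zh,Wa} for larger $n$. Kakeya estimates account for the factor $k^n$, but not for the factor $r$.

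We solve this incidence problem under the transversality hypothesis of the joints problem and the multilinear Kakeya theorem \cite{BCT}.

\begin{definition}
A \emph{transversal $(s,u)$-configuration} is a Borel probability measure $\fm$ on pairs $(p,\ell)$, where $\ell\subset\R^n$ is a line and $p\in\ell$, such that almost surely
\begin{itemize}
\item the conditional law of $p$ given $\ell$ has dimension at least $s$;
\item the conditional law of the direction of $\ell$ given $p$ has dimension at least $u$, and is not supported in a hyperplane.
\end{itemize}
Here a measure has dimension at least $s$ if its lower local dimension is at least $s$ almost everywhere.
\end{definition}

Throughout, $n\ge2$, $0<s\le1$, $0\le u\le n-1$, and
\[ \Phi(s,u):=ns+\lfloor u\rfloor(1-s)+\min\{u-\lfloor u\rfloor,1-s\}. \]

\begin{thm}\label{mainH}
If $\fm$ is a transversal $(s,u)$-configuration in $\R^n$ and $K$ is a Borel set with $\fm\{p\in K\}>0$, then $\Hd K\ge\Phi(s,u)$. Equality is attained for all $n,s,u$.
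\end{thm}

There is a single-scale version. A non-empty finite set, or multiset, $A$ is a \emph{$(\delta,s,C)$-set} if $|A\cap B(x,r)|\le Cr^s|A|$ for all $x$ and $r\ge\delta$.

\begin{thm}\label{mainD}
For every $\eta>0$ there is $\epsilon>0$ such that the following holds for small $\delta$. Let $P\subset B(0,1)\subset\R^n$ be non-empty and $\delta$-separated, and let $\calT$ be a finite family of $\delta$-tubes. Declare some of the pairs $(p,T)$ with $p\in T$ incident, and let $P(T)$ and $\calT(p)$ be the points incident to $T$ and the tubes incident to $p$. Assume for all $T\in\calT$ and $p\in P$ that
\begin{itemize}
\item[(a)] $P(T)$ is a $(\delta,s,\delta^{-\epsilon})$-set;
\item[(b)] the directions of the tubes in $\calT(p)$ form a $(\delta,u,\delta^{-\epsilon})$-set;
\item[(c)] for every hyperplane, at least $\delta^{\epsilon}|\calT(p)|$ tubes of $\calT(p)$ make an angle at least $\delta^\epsilon$ with it.
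\end{itemize}
Then $|P|\ge\delta^{-\Phi(s,u)+\eta}$.
\end{thm}

For $n=2$ the exponent is $\min\{2s+u,1+s\}$, which is the numerology of \cite{RW}. For $u\le1-s$ the theorem gives \eqref{GK}, up to $\delta^\eta$, in every dimension. For larger $u$, \eqref{GK} can fail, because the directions at a point may fill up a subspace. If this is forbidden, \eqref{GK} persists until it reaches the exponent $n-1+s$.

\begin{thm}\label{mainR}
In Theorem \ref{mainD}, let $u>0$, and assume further for every $p$ that
\begin{itemize}
\item[(d)] the directions of $\calT(p)$ are covered by $\delta^{-\epsilon}r^{-u}$ caps of radius $r$, for $\delta\le r\le1$;
\item[(e)] every convex set $C\subset S^{n-1}$ containing a $\delta$-cap contains at most $\delta^{-\epsilon}|C|^{u/(n-1)}|\calT(p)|$ of these directions, where $|C|$ is surface measure.
\end{itemize}
Then $|P|\ge\delta^{-\min\{ns+u,\,n-1+s\}+\eta}$.
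\end{thm}

\begin{cor}\label{corF}
Assume either that $n=3$ and (a)--(c) hold, or that $n$ is arbitrary, $u>0$ and (a)--(e) hold. If $|\calT|\ge\delta^{1-n+\epsilon}$, $|\calT(p)|\le\delta^{-u-\epsilon}$ for all $p$, and $\epsilon,\delta$ are small enough, then
\[ |P|\ge\delta^{-\frac{n-1}{2}-\frac{n+1}{2}s+\eta}. \]
\end{cor}

Indeed, double counting gives $|P|\ge\delta^{1-n-s+u+3\epsilon}$. Where the theorems give the exponent $ns+u$, multiply the two bounds. In the remaining cases they give at least $1+2s$ and $n-1+s$, respectively, which suffices.

\begin{remark}
We do not prove Conjecture \ref{conj}. The lines of a Furstenberg set need not meet transversally; they may be \emph{plany} in the sense of \cite{KLT}. Our theorems are related to Conjecture \ref{conj} as the multilinear Kakeya theorem is related to the Kakeya conjecture.
\end{remark}

\subsection{Projections}
The main external input in our proof is the $ABC$ theorem, which concerns the projections $(a,b)\mapsto a+cb$ of a planar product set. Write $|A|_\delta$ for the $\delta$-covering number of $A$.

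\begin{thm}[Orponen--Shmerkin \cite{OS}]\label{ABC}
Let $0<\beta\le\alpha<1$ and $\alpha-\beta<\gamma\le1$. There is $\chi>0$ such that the following holds for small dyadic $\delta$. If $A,B\subset\delta\Z\cap[0,1]$ and $C\subset\delta\Z\cap[\frac12,1]$, if $0<|A|\le\delta^{-\alpha}$, and if $B$ is a $(\delta,\beta,\delta^{-\chi})$-set and $C$ is a $(\delta,\gamma,\delta^{-\chi})$-set, then $|A+cB|_\delta\ge\delta^{-\chi}|A|$ for some $c\in C$.
\end{thm}

Theorem \ref{mainD} in turn extends this result to all dimensions.

\begin{cor}\label{corABC}
Let $\alpha<\Phi(s,u)-s$ and $\kappa>0$. There is $\epsilon>0$ such that the following holds for small $\delta$. Let $A,B\subset[0,1]^{n-1}$ and $C\subset[0,1]$ be $\delta$-separated, with $0<|A|\le\delta^{-\alpha}$. Assume that $C$ is a $(\delta,s,\delta^{-\epsilon})$-set, that $B$ is a $(\delta,u,\delta^{-\epsilon})$-set, and that at most $\delta^{-\epsilon}r^\kappa|B|$ points of $B$ lie within distance $r\ge\delta$ of any affine hyperplane. Then $|A+cB|_\delta\ge\delta^{-\epsilon}|A|$ for some $c\in C$.
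\end{cor}

\subsection{Outline of the paper}
Section \ref{secRed} deduces all the lower bounds from one entropy inequality, Theorem \ref{main}, and gives the sharp examples. Theorem \ref{main} is proved in Section \ref{secInc}, using two propositions whose proofs fill Sections \ref{secMann} and \ref{secK}.

The idea is the following. At the angular scale $2^{-a}$, the lines through a point determine subspaces $E(a,\varphi)$, $0<\varphi<1$, in which their directions have dimension at least $\varphi$ per coordinate. Suppose that the points on a line have dimension $\sigma$ at the scale $2^{-r}$. Inside a box of length $2^{-r}$ and width $2^{-a-r}$, the configuration resembles a product. A sum-product theorem then shows that, at the scale $2^{-a-r}$, it has dimension at least $\min\{1,\varphi+\sigma\}$ per coordinate of $E(a,\varphi)$. Combining these estimates over all $a$ and $r$ is a sumset problem for sequences of subspaces, which we solve by an inequality of Mann type.

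Several ideas are borrowed. The passage to product-like sets in a thin box comes from \cite{Or}. The boxes are the phase space rectangles of \cite{CPZ}, and the averaging of entropy over scales follows \cite{HS}. The subspaces $E(a,\varphi)$ imitate the Harder--Narasimhan filtration. Section \ref{secMann} adapts to the setting of \cite{Ma} the submodular proof of Kneser's inequality, for which see \cite{Ta}.

\subsection{Some notation}
We put $m=n-1$ and write points as $p=(x,y)\in\R\times\R^m$. A line with direction $(1,v)$ has \emph{slope} $v$. The $r$-neighbourhood of $G$ is $G(r)$, the ball $B(0,r)$ is $B(r)$, and $|\cdot|$ denotes cardinality or volume. For a real vector $z$, we write $z_k$ for $z$ rounded down to the grid of mesh $2^{-k}$.

Logarithms have base $2$. Entropy and mutual information are $H$ and $I$, and $\imath(X|Y)=-\log\PP(X|Y)$, so that $H(X|Y)=\EE\,\imath(X|Y)$. We work with sequences of objects, suppress the index, and pass to subsequences freely. The abbreviation \emph{whp} means ``with probability tending to $1$''. We say that $X$ \emph{determines} $Y$ if, given $X$, there are $O(1)$ possibilities for $Y$.

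\section{Reductions to an entropy inequality}\label{secRed}

We use two elementary facts. First, $\imath(X|Y,W)>\imath(X|W)+t$ has probability at most $2^{-t}$. Hence, for a parameter $w\to\infty$,
\begin{equation}\label{I1}
I(X;Y|W)=o(w)\quad\Longrightarrow\quad\imath(X|Y,W)=\imath(X|W)+o(w)\text{ whp}.
\end{equation}
Second, if two probability measures satisfy $\PP\le2^{o(w)}\fm$, then
\begin{equation}\label{I2}
\imath_\PP(X|Y)=\imath_\fm(X|Y)+o(w)\qquad\PP\text{-whp}.
\end{equation}
Indeed, the relative densities of the laws of $(X,Y)$ and of $Y$ are at most $2^{o(w)}$, and each is below $2^{-t}$ with $\PP$-probability at most $2^{-t}$.

\begin{thm}\label{main}
Let $N\to\infty$. Let $p=(x,y)\in\R^n$ and $v^0,\dots,v^m\in\R^m$ be uniformly bounded random vectors, and let $\ell^i$ be a random variable which specifies $v^i$ and $y-xv^i$ up to an error $O(2^{-N})$. Assume that whp
\[ |\det(v^1-v^0,\dots,v^m-v^0)|\ge2^{-o(N)}, \]
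and, uniformly for $0\le k\le N$,
\[ \imath(x_k|\ell^i)=NF_i(k/N)+o(N),\qquad\imath(v^0_k|p)=Ng(k/N)+o(N). \]
Here $F_i$ and $g$ are non-decreasing Lipschitz functions on $[0,1]$ with $F_i(t)\ge st$ and $g(t)\ge ut$. Then
\[ H(p_N)\ge(\Phi(s,u)-o(1))N. \]
Assume further that $g(t)=ut$ with $u>0$, and that whp the law of $v^0$ given $p$ assigns mass at most $2^{o(N)}|C|^{u/m}$ to every convex set $C$ containing a $2^{-N}$-ball. Then $\Phi(s,u)$ may be replaced by $\min\{ns+u,m+s\}$.
\end{thm}

\subsection{Proofs of the lower bounds}

\begin{lemma}\label{unif}
Let $\fm$ be a law of $(p,\ell)$, and let $\QQ$ be a law of $(p,\ell^0,\dots,\ell^m)$ under which each $(p,\ell^i)$ has law at most $2^{o(N)}\fm$. Assume $\QQ$-almost surely that $p$ and the slopes $v^i$ are uniformly bounded, that the determinant bound holds, and that
\[ \imath_\fm(x_k|\ell^i)\ge sk-o(N),\qquad\imath_\fm(v^0_k|p)\ge uk-o(N),\qquad k\le N. \]
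Then, along a subsequence, the determinant and information hypotheses of Theorem \ref{main} hold after conditioning $\QQ$ on an event of probability $2^{-o(N)}$.
\end{lemma}

\begin{proof}
Whp the displayed quantities are $O(N)$. Record their integer parts at about $\sqrt N$ equally spaced values of $k$. There are $2^{o(N)}$ outcomes; condition on the likeliest, and call the result $\PP$. By \eqref{I2}, the corresponding quantities for $\PP$ are whp constant up to $o(N)$. They are therefore within $o(N)$ of their means, which are Lipschitz in $k$. Monotonicity in $k$ and the Arzel\`a--Ascoli theorem complete the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainD} and \ref{mainR}]
Take counterexamples with $\epsilon\to0$ and $\delta\sim2^{-N}\to0$. Let $\fm$ be uniform on the incident pairs. Sample $(p,\ell^0)$ from $\fm$. Then choose $\ell^1,\dots,\ell^m$ in turn, uniformly among the tubes in $\calT(p)$ making an angle at least $\delta^\epsilon$ with a hyperplane that contains the previous directions. By (c), the law of $(p,\ell^i)$ is at most $\delta^{-\epsilon}\fm$. After a rotation, all the slopes are bounded with probability at least $\frac12$; condition on this. Lemma \ref{unif} and Theorem \ref{main} now contradict $H(p_N)\le\log|P|$.

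For Theorem \ref{mainR}, (d) forces $g(t)=ut$. Also, whp $\PP(\cdot|p)\le2^{o(N)}\fm(\cdot|p)$, so (e) gives the hypothesis on convex sets.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{mainH}]
Sample $p$, and then $\ell^0,\dots,\ell^m$ independently from $\fm(\cdot|p)$. For almost every $p$ the directions span $\R^n$ with positive probability. Decrease $s$ slightly, and also $u$ if it is positive; this is harmless since $\Phi$ is continuous. After a rotation, there is an event of positive probability on which $p\in K$, the point and the slopes are bounded, the determinant is bounded from below, and the inequalities in Lemma \ref{unif} hold for all $k$ with errors $O(1)$.

Let $\gamma>\Hd K$. Cover $K$ by tiny dyadic cubes $Q$ with $\sum\operatorname{side}(Q)^\gamma\le1$. For some large $N$, the cubes of side $2^{-N}$, which number at most $2^{\gamma N}$, carry a portion $\gtrsim N^{-2}$ of the event. Condition on this portion. Lemma \ref{unif} and Theorem \ref{main} give $\gamma\ge\Phi(s,u)$.
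\end{proof}

\begin{proof}[Proof of Corollary \ref{corABC}]
By the discrete Frostman lemma we may assume $|C|\le\delta^{-s}$. Suppose that the conclusion fails. Take the tubes around the lines $y=a+xb$, $(a,b)\in A\times B$, each incident to the points $(c,a+cb)$, $c\in C$, with the second coordinate rounded to a $\delta$-grid. There are $\lesssim\delta^{-\epsilon}|A||C|\le\delta^{-\epsilon-\alpha-s}$ points. Repeatedly delete points and tubes whose degree is less than a quarter of the original average for their kind. Some incidences survive. Each remaining tube has $\gtrsim|C|$ points, and each remaining point has $\gtrsim\delta^\epsilon|B|$ tubes, with each slope occurring $O(1)$ times. So, after a bounded rescaling, (a)--(c) hold with $O_\kappa(\epsilon)$ in place of $\epsilon$. This contradicts Theorem \ref{mainD}.
\end{proof}

\subsection{Sharpness}
The examples are versions of the usual lattice construction. Let $N_k=k!$, for $k$ at least a large constant $k_0$. For $\theta\in[0,1]$ put $M_k(\theta)=\lceil\theta N_k\rceil+2(k-1)!$. Let $\mu_\theta$ be the law of a number in $[0,1]$ whose binary digits vanish at the positions in $\bigcup_k(M_k(\theta),N_k]$ and are independent and fair elsewhere. Then $\mu_\theta$ is non-atomic and has dimension at least $\theta$.

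Assume $s+\theta<1$, and let $L_k=M_k(s)+M_k(\theta)$. For $x\in\spt\mu_s$ and $v\in\spt\mu_\theta$ we have $xv\in2^{-L_k}\Z+[0,2^{1-N_k}]$. Let $Y_k\subset\R$ consist of the numbers whose digits vanish in $(L_j,N_j-j]$ for $k_0\le j\le k$. Let $\lambda_k$ be Lebesgue measure on $Y_k$, normalised so that $\lambda_k[0,1]=1$, and let $\lambda$ be the weak limit. If $s+\theta\ge1$, take $Y_k=\R$ instead.

Choose $(\theta_1,\dots,\theta_m)=(1,\dots,1,u-\lfloor u\rfloor,0,\dots,0)$ with sum $u$. Let $\boldsymbol\mu$, $\mathbf Y_k$, $\boldsymbol\lambda_k$, $\boldsymbol\lambda$ be the corresponding $m$-fold products. Restrict $d\mu_s(x)\,d\boldsymbol\mu(v)\,d\boldsymbol\lambda_k(y)$ to
\[ \{y\in[0,1]^m,\ y-xv\in\mathbf Y_k\}. \]
The condition at level $j$ fails with probability $O(2^{-j})$, so the mass is at least $\frac12$. Let $\fm$ be a normalised weak limit, viewed as a law of the point $(x,y)$ and the line through it with slope $v$.

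In both coordinate systems $(x,v,y)$ and $(x,v,y-xv)$, we have $\fm\le2\mu_s\times\boldsymbol\mu\times\boldsymbol\lambda$. So the law of $x$ given the line is absolutely continuous with respect to $\mu_s$. Likewise, the law of $v$ given the point is absolutely continuous with respect to $\boldsymbol\mu$, which gives no mass to affine hyperplanes. Thus $\fm$ is a transversal $(s,u)$-configuration. Counting cubes of side $2^{-N_k}$ shows that its points lie in a set of dimension at most $s+\sum_i\min\{1,s+\theta_i\}=\Phi(s,u)$.

\section{An incidence bound for random points and lines}\label{secInc}

In this section we prove Theorem \ref{main}. We start by stating the two auxiliary results.

The first concerns a lattice, with operations $+$ and $\cap$, a least element $0$ and a greatest element. We assume that it carries a non-decreasing real function $\dim$ with $\dim0=0$ and
\begin{equation}\label{modular}
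\dim(A+B)+\dim(A\cap B)=\dim A+\dim B.
\end{equation}

\begin{proposition}\label{mann}
Let $S\subset\{0,\dots,M-1\}$ satisfy $|S\cap[0,k)|\ge sk$ for all integers $k\le M$. Let $X_a,V_a$, $0\le a<M$, be elements of the lattice such that $X_a\subset V_c$ whenever $c-a\in S+\{0,1\}$. Put $\overline X_a=\sum_{b\le a}X_b$ and $V^\circ_a=\bigcap_{c\ge a}V_c$. Then
\[ \sum_a(\dim V_a-\dim X_a)\ge s\sum_a\big(\dim\overline X_a-\dim(\overline X_a\cap V^\circ_a)\big). \]
\end{proposition}

For the second, let $w\to\infty$ through powers of $2$. A \emph{body} is a symmetric convex set $C$ with $B(2^{-w})\subset C\subset B(O(1))\subset\R^m$. Tile $\R^m$ by translates of a box comparable to $C$. We call these \emph{$C$-cells}, and write $[z]_C$ for the cell containing $z$. For a subspace $E$, let $\widehat E=(E\cap B(1))+B(2^{-w})$.

A pair of measures $\mu\le\mu_0$ on $[0,1)^m$ is \emph{$\varphi$-rich in $E$} if $\mu_0$ is a probability measure supported within $O(2^{-w})$ of a translate of $E$, and, for each fixed dyadic interval $[\beta,\beta']\subset[0,1]$,
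\begin{equation}\label{rich}
\mu\big(Q\cap G(2^{-\beta'w})\big)\le2^{-\varphi(\dim E-\dim G)(\beta'-\beta)w+o(w)}\mu_0(Q).
\end{equation}
This is required uniformly over dyadic cubes $Q$ of side $2^{-\beta w}$ and affine subspaces $G$ with $\dim G<\dim E$. A measure $\nu$ on $[-1,1]$ is \emph{$\sigma$-Frostman} if its mass is at most $1$ and $\nu(B(\tau,r))\le2^{o(w)}r^\sigma$ for $r\ge2^{-w}$.

\begin{proposition}\label{kneser}
Let $0<\varphi,\sigma\le1$, let $(\mu,\mu_0)$ be $\varphi$-rich in $E$, and let $\nu$ be $\sigma$-Frostman. Let $A\ne\emptyset$ and $A_\tau$ be subsets of $2^{-w}\Z^m\cap B(O(1))$ with $|A_\tau|\le2^{o(w)}|A|$ and
\[ (\mu\times\nu)\{(\xi,\tau):\dist(z+\tau\xi,A_\tau)\lesssim2^{-w}\}\ge2^{-o(w)},\qquad z\in A. \]
Then, for every body $C$, some $(C+\widehat E)$-cell contains points of $A$ from at least
\[ 2^{-o(w)}\big(|C+\widehat E|/|C|\big)^{\min\{1,\varphi+\sigma\}} \]
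different $C$-cells.
\end{proposition}

Now assume the hypotheses of Theorem \ref{main}, and write $v=v^0$, $\ell=\ell^0$. The functions $F_i$ are necessarily $1$-Lipschitz, and they and $g$ vanish at $0$. Fix a small $\eta>0$, an integer $q\ge1/\eta$, and an integer $K\ge1/\eta$ to be specified below. Implicit constants may depend on these, except in the terms $O(\eta)$ and $O(\sqrt\eta)$.

\subsection{Finding the scale and the subspaces}
For integers $a,w$, put $\xi=2^a(v-v_a)$. Let $B$ be a discrete random variable, let $E\subset\R^m$ be a subspace which is a function of $B$, and let $\pi_E$ be the projection onto $E^\perp$. For $0\le\varphi\le1$, the \emph{value} of $(B,E)$ is
\[ \tfrac1wH\big(\xi_w\,\big|\,p,v_a,B,(\pi_E\xi)_w\big)-\varphi\,\EE\dim E. \]
Let $\Theta_\varphi(a,w)\in[0,m]$ be the supremum of the values. Rounding $E$ to a $2^{-w}$-net and replacing $B$ by the rounded subspace lowers the value by at most $O(1/w)$. So there is a random subspace $E(a,\varphi)$ of entropy $O(w)$ whose value, with $B=E(a,\varphi)$, is $\Theta_\varphi(a,w)-O(1/w)$.

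Split the \emph{window} $[a,a+w]$ into subwindows of length $w'$. By the chain rule, $\Theta_\varphi(a,w)$ is at most the average of $\Theta_\varphi$ over the subwindows, plus $O(1/w')$. Thus the mean of $\Theta_\varphi(a,w)$ over $a\in w\Z\cap[0,N]$ is bounded and essentially monotone in $w$. By pigeonholing, we find a power of two $w=o(N)$ such that $\sqrt N$ and all the errors $o(N)$ in the hypotheses are $o(w)$, and such that all but a proportion $o(1)$ of the windows with $a\in w\Z\cap[0,N]$ satisfy:
\begin{itemize}
\item[(W1)] for each fixed $l$ and each $\varphi\in\{1/q,\dots,(q-1)/q\}$, the average of $\Theta_\varphi$ over the subwindows of length $2^{-l}w$ is at most $\Theta_\varphi(a,w)+o(1)$.
\end{itemize}
By Lebesgue's differentiation theorem, all but a proportion $o(1)$ also satisfy:
\begin{itemize}
\item[(W2)] the functions $NF_i(\cdot/N)$ and $Ng(\cdot/N)$ are within $o(w)$ of their chords over the window.
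\end{itemize}
Call such windows \emph{good}. The slopes of these chords are the \emph{slopes} of $F_i$ and $g$ on the window.

\begin{lemma}\label{subspaces}
Let $[a,a+w]$ be a good window, on which $g$ has slope $u'$.
\begin{itemize}
\item[(i)] Whp, $\frac1q\sum_{k=1}^{q-1}\dim E(a,k/q)\ge u'-m/q-o(1)$.
\item[(ii)] Let $E=E(a,\varphi)$ with $\varphi$ as in (W1). There is an event $\Omega$, occurring whp, such that the measures $\mu=\PP(\Omega,\xi_w\in\cdot\,|W)$ and $\mu_0=\PP(\xi_w\in\cdot\,|W)$ are $\varphi$-rich in $E$, uniformly in $W=(p,v_a,E,(\pi_E\xi_w)_w)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Set $E(a,0)=\R^m$ and $E(a,1)=\{0\}$; both are optimal up to $o(1)$. Condition on a value of the vector $(d_k)=(\dim E(a,k/q))$ whose probability does not tend to zero. Let $\theta_k$ be the value of $E(a,k/q)$, at $\varphi=k/q$, under this conditioning. Then $\theta_0=u'+o(1)$ and $\theta_q=0$. We may replace $E(a,(k+1)/q)$ by $E(a,k/q)$ on this event only, so optimality gives $\theta_k-d_k/q\le\theta_{k+1}+o(1)$. Now sum over $0\le k<q$.

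(ii) Fix $\epsilon>0$ and a dyadic interval $[\beta,\beta']$, and let $w'=(\beta'-\beta)w$. The numbers
\[ \theta=\tfrac1{w'}H(\xi_{\beta'w}|W,\xi_{\beta w})-\varphi\,\EE\dim E \]
average, over the dyadic intervals of this length, to $\Theta_\varphi(a,w)-o(1)$. Each is at most $\Theta_\varphi(a+\beta w,w')+o(1)$. By (W1), equality holds up to $o(1)$.

For each value of $(W,\xi_{\beta w})$, greedily remove disjoint sets $\Gamma_1,\Gamma_2,\dots$ of cubes of side $2^{-\beta'w}$, for as long as possible. We require that the cubes of $\Gamma_i$ meet $G_i(2^{-\beta'w})$ for an affine subspace $G_i$ with $\dim G_i<\dim E$, and that $\Gamma_i$ has conditional probability at least $2^{-(\varphi(\dim E-\dim G_i)-\epsilon)w'}$. If $\xi$ lies in $\Gamma_i$, put $J=i$ and let $E'$ be the subspace parallel to $G_i$. Otherwise put $J=0$ and $E'=E$. Then
\[ H(J|W,\xi_{\beta w})\le\big(\varphi\,\EE(\dim E-\dim E')-\epsilon\PP(J\ne0)\big)w'+1. \]
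Hence $E'$, with the label $B=(E,(\pi_E\xi_w)_w,J,E')$, has value at least $\theta+\epsilon\PP(J\ne0)-o(1)$ on the subwindow. It follows that $J=0$ whp. On this event \eqref{rich} holds with a loss $2^{\epsilon w}$. To get $\Omega$, let $\epsilon\to0$ and let the number of intervals grow, both slowly.
\end{proof}

\subsection{Finding product structure}
For $a+r\le N$, define
\[ Z(a,r):=\big(v_a,\ x_r,\ (y-(x-x_r)v_a)_{a+r}\big). \]
The last entry is, up to $O(2^{-a-r})$, the height of the line $\ell$ above $x_r$. In particular $(\ell,x_r)$ determines $Z(a,r)$. Also, $Z(a,r)$ is a function of $(p,v_a)$. The \emph{local coordinates} at $(a,r)$ are
\[ \tau=2^r(x-x_r),\quad\xi=2^a(v-v_a),\quad z=\big\{2^{a+r}(y-(x-x_r)v_a)\big\},\quad\zeta=z-\tau\xi, \]
where braces denote fractional parts. From now on they are rounded to $w$ digits. The pairs
\begin{equation}\label{refine}
Z(a,r+w)\text{ and }(Z(a,r),\tau,z),\qquad Z(a+w,r)\text{ and }(Z(a,r),\xi,\zeta)
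\end{equation}
each consist of two variables which determine one another.

Let $h$ be the largest multiple of $w$ with $h\le N/(K+2)$. Choose $\alpha\in\{w,2w,\dots,h\}$ and $\rho\in\{0,w,\dots,h-w\}$ uniformly and independently, and set
\[ a_i=\alpha+ih,\qquad r_j=\rho+jh,\qquad c_j=\alpha+\rho+jh. \]
Let $u_i$, $\sigma_j$ and $\sigma^l_j$ be the slopes of $g$, $F_0$ and $F_l$ on the windows starting at $a_i$, $r_j$ and $c_j$, respectively. Approximating $g'$ and $F_l'$ in $L^1$ by continuous functions, we see that for large $K$, with probability at least $1-\eta$,
\begin{equation}\label{sums}
\begin{gathered}
\sum_{i<k}u_i\ge uk-\eta K,\qquad\sum_{j<k}\sigma^l_j\ge sk-\eta K,\\
\sum_{j<k}\min\{\sigma_j,\sigma_{j+1}\}\ge sk-\eta K
\end{gathered}
\end{equation}
for all $k\le K$ and $1\le l\le m$. This fixes $K$. Whp, all the windows involved are good.

Let $\Lambda$ record $v^0_w,\dots,v^m_w$, the $w$ digits of $v$ following each $a_i$, and the subspaces $E(a_i,k/q)$, for $i<K$ and $0<k<q$. Its definition does not involve $\rho$, and $H(\Lambda)=O(w)$. We claim that whp the offsets $\alpha,\rho$ satisfy, for $i+j<K$, $Z=Z(a_i,r_j)$ and the local coordinates there,
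\begin{equation}\label{indep}
I(\Lambda;\tau,z|Z)=o(w),\qquad I(\tau;\Lambda,\zeta|Z)=o(w),
\end{equation}
and, for $j<K$ and $1\le l\le m$,
\begin{equation}\label{indep2}
I(\Lambda;x_{c_j+w}|\ell^l,x_{c_j})=o(w).
\end{equation}
Indeed, by \eqref{refine} the first quantity is $H(\Lambda|Z(a_i,r_j))-H(\Lambda|Z(a_i,r_j+w))+O(1)$. This telescopes in $\rho$, so its mean is $O(w^2/h+1)=o(w)$. The same argument gives \eqref{indep2}. Since $\Lambda$ contains $\xi$, the second quantity in \eqref{indep} equals $I(\tau;\xi,\zeta|Z)+I(\tau;\Lambda|Z,\xi,\zeta)$. Here the first term is $H(\tau|Z(a_i,r_j))-H(\tau|Z(a_i+w,r_j))+O(1)$, which telescopes in $\alpha$. The second is bounded as the first quantity was, with $a_i+w$ in place of $a_i$. Markov's inequality proves the claim.

\subsection{Adding up estimates from different boxes}
Each $c_j$ equals $a_i+r_{j-i}$ in many ways, and different choices will give information about different subspaces. We need a way to add these contributions.

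Let $b_0=w$, $b_{i+1}=a_i$ for $0\le i<K$, and $b_{K+1}=\infty$. For $c\in w\Z\cap[w,N]$ put $t_i=(c-b_i)^+$ and $Z_i=Z(c-t_i,t_i)$, and define
\[ \calE(c):=H(Z_0|\Lambda)-\sum_{i=1}^{K+1}H(x_{t_{i-1}}|Z_i,\Lambda),\qquad\Delta(c):=\calE(c+w)-\calE(c). \]
Since $(\ell,x_{t_i})$ determines $Z_i$, the sum is at least $H(x_c|\ell)-O(w)$. Hence
\begin{equation}\label{total}
\calE(w)\ge0,\qquad\calE(c)\le H(p_N)-sc+o(N).
\end{equation}
For $b_i\le c$, let $z^i$ be the local coordinate $z$ at $(b_i,t_i)$, and let $Y_i=(Z_i,x_{t_i+w},\Lambda)$.

\begin{lemma}\label{transport}
Let $B(2^{-w})=C_0\subset C_1\subset\dots\subset C_L$ be bodies which are functions of $\Lambda$, with $L=O(1)$ and $C_L\supset B(1)$. Then
\[ \Delta(c)\ge\sum_{l=1}^L\ \max_{i\,:\,b_i\le c}H\big([z^i]_{C_{l-1}}\,\big|\,[z^i]_{C_l},Y_i\big)-O(1). \]
\end{lemma}

\begin{proof}
All entropies are conditioned on $\Lambda$, and we ignore errors $O(1)$. Let $k$ be the last index with $b_k\le c$. Let $T_i(c)$ be the $i$th term of the sum defining $\calE(c)$, and put $e_i=H(x_{t_i+w}|Z_i)$ and $Y_i^*=(Y_i,x_{t_{i-1}+w})$. The variable $Z_i$ locates $\ell$ to within $O(2^{-c})$ above an interval of length $2^{-t_i}$, so $(Z_i,x_{t_{i-1}})$ determines $Z_{i-1}$.

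By \eqref{refine}, passing from $c$ to $c+w$ increases $H(Z_0)$ by $e_0+H(z^0|Y_0)$. For $1\le i\le k$,
\begin{align*}
T_i(c+w)&=H(x_{t_{i-1}+w}|Y_i)-I(z^i;Y_i^*|Y_i)\\
&\le T_i(c)+e_{i-1}-e_i-I(z^i;Y_i^*|Y_i).
\end{align*}
Moreover $T_{k+1}(c+w)\le T_{k+1}(c)+e_k$, and the later terms vanish. The numbers $e_i$ cancel, leaving
\begin{equation}\label{increment}
\Delta(c)\ge H(z^0|Y_0)+\sum_{i=1}^kI(z^i;Y_i^*|Y_i).
\end{equation}

Write $H_l(z|Y)=H([z]_{C_{l-1}}|[z]_{C_l},Y)$, so that $\sum_lH_l(z|Y)=H(z|Y)$. Given $Y_i^*$, we know $x$ to within $2^{-t_{i-1}-w}$, and $|v_{b_i}-v_{b_{i-1}}|\lesssim2^{-b_{i-1}}$. So $Y_i^*$ determines both $Y_{i-1}$ and $z^i-z^{i-1}$. Therefore $H_l(z^i|Y_i^*)\le H_l(z^{i-1}|Y_{i-1})$, and
\[ \max_{i\le k}H_l(z^i|Y_i)\le H_l(z^0|Y_0)+\sum_{i=1}^k\big(H_l(z^i|Y_i)-H_l(z^i|Y_i^*)\big), \]
because the summands are non-negative. Summing over $l$ gives the right side of \eqref{increment}.
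\end{proof}

In particular $\Delta(c)\ge-O(1)$. For fixed $\alpha$, the numbers $c_j$ are distinct as $\rho$ and $j$ vary. By \eqref{total} and averaging, we may therefore fix $\alpha,\rho$ such that the windows are good, \eqref{sums}--\eqref{indep2} hold, and
\begin{equation}\label{upper}
\frac1{Kw}\sum_{j<K}\Delta(c_j)\le\frac{H(p_N)}N-s+O(\eta).
\end{equation}
We pass to a subsequence along which $u_i,\sigma_j,\sigma_j^l$ converge, and use the same letters for the limits.

\subsection{Two local estimates}
The first estimate gives the gain coming from the many lines through a point.

\begin{lemma}\label{local}
Let $i+j<K$, $\sigma_j>0$, $Z=Z(a_i,r_j)$ and $E=E(a_i,\varphi)$, with $\varphi$ as in (W1). Let $C$ be a body which is a function of $\Lambda$, and put $C^+=C+\widehat E$ and $\lambda=\min\{1,\varphi+\sigma_j\}$. Then
\[ H\big([z]_C\,\big|\,[z]_{C^+},Z,\tau,\Lambda\big)\ge\lambda\,\EE\log(|C^+|/|C|)-o(w). \]
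\end{lemma}

\begin{proof}
Let $W=(Z,E,(\pi_E\xi)_w)$, $\mu_0=\PP(\xi\in\cdot\,|W)$ and $\mu=\PP(\Omega,\xi\in\cdot\,|W)$. Since $Z$ is a function of $(p,v_{a_i})$, averaging Lemma \ref{subspaces}(ii) shows that $(\mu,\mu_0)$ is $\varphi$-rich in $E$. Since $(\ell,x_{r_j})$ determines $Z$, whp $\imath(\tau_k|Z)\ge\sigma_jk-o(w)$ for all $k\le w$. Restricting the law of $\tau$ given $Z$ to the values with this property gives a $\sigma_j$-Frostman measure $\nu$.

Let $(\tau^*,z^*)$ be a conditionally independent copy of $(\tau,z)$ given $(Z,\Lambda,\zeta)$. Then
\[ z^*=z+(\tau^*-\tau)\xi+O(2^{-w}). \]
By \eqref{indep} and \eqref{I1}, whp and up to errors $o(w)$,
\begin{equation}\label{same}
\imath(z|Z,\tau)=\imath(z|Z,\Lambda,\tau)=\imath(\zeta|Z,\Lambda,\tau)=\imath(\zeta|Z,\Lambda)=\imath(z^*|Z,\tau^*).
\end{equation}
Also by \eqref{indep}, both $I(\xi;\tau,z|W)$ and $I(\tau^*;\Lambda,\tau,z|Z)$ are $o(w)$. Since whp $\mu(\xi)\ge\mu_0(\xi)/2$, it follows that whp
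\begin{equation}\label{dom}
\PP(\xi,\tau^*|W,\tau,z)\le2^{o(w)}\mu(\xi)\nu(\tau^*).
\end{equation}
Whp, the event that \eqref{same} and \eqref{dom} hold has probability at least $\frac12$ given $(W,\tau,z)$. For such $(W,\tau,z)$, a set of pairs $(\xi,\tau^*)$ of $\mu\times\nu$ measure $2^{-o(w)}$ has the following property: $z+(\tau^*-\tau)\xi$ is within $O(2^{-w})$ of a point $z^*$ with $\PP(z^*|Z,\tau^*)\ge2^{-o(w)}\PP(z|Z,\tau)$.

If the lemma fails, then for some $\epsilon>0$, with probability at least $\epsilon$,
\begin{equation}\label{bad}
\imath\big([z]_C\,\big|\,[z]_{C^+},Z,\tau,\Lambda\big)\le\lambda\log(|C^+|/|C|)-\epsilon w.
\end{equation}
By pigeonholing, we can fix $(Z,\Lambda,\tau)$, and hence $W$, and find a set $A$ of values $z$ which satisfy \eqref{bad}, the conclusion of the previous paragraph, and $\PP(z|Z,\tau)\ge2^{-o(w)}/|A|$. For the last condition, take $A$ in a dyadic level set of $\PP(\cdot|Z,\Lambda,\tau)$ and use \eqref{same}.

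Now Proposition \ref{kneser} applies, with $\nu$ translated by $-\tau$ and with
\[ A_{\tau^*-\tau}=\{z^*:\PP(z^*|Z,\tau^*)\ge2^{-o(w)}/|A|\}. \]
But by \eqref{bad}, the points of $A$ in any one $C^+$-cell meet at most $2^{-\epsilon w}(|C^+|/|C|)^\lambda$ different $C$-cells. This is a contradiction.
\end{proof}

The second estimate is the only place where transversality is used. Let $D_l$ be the span of $v^1_w-v^0_w,\dots,v^l_w-v^0_w$. For a body $C$ put
\[ \beta_l(C)=\tfrac1w\log\big(|C+\widehat D_l|/|C+\widehat D_{l-1}|\big),\qquad1\le l\le m. \]
Up to $o(1)$, these numbers lie in $[0,1]$, decrease as $C$ grows, and sum to $\frac1w\log(1/|C|)$.

\begin{lemma}\label{joint}
At $c=c_j$, for every body $C$ which is a function of $\Lambda$,
\[ H([z^0]_C|Y_0)\ge w\sum_{l=1}^m\sigma^l_j\,\EE\beta_l(C)-o(w). \]
\end{lemma}

\begin{proof}
The variables $Y_0$ and $(p_c,\Lambda)$ determine each other. Write $2^c(p-p_c)=\sum_{k=0}^m\gamma^k(1,v^k_w)$, and round the coefficients to $w$ digits. By transversality, $|\gamma^k|\le2^{o(w)}$. Up to a translation determined by $Y_0$, and an error $O(2^{-w})$, we have $z^0=\sum_{k\ge1}\gamma^k(v^k_w-v^0_w)$.

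Put $C_l=C+\widehat D_l$ and $\Gamma_l=(Y_0,(\gamma^k)_{k\ne l})$. The following three statements hold up to $2^{o(w)}$ possibilities. First, $\Gamma_l$ determines $[z^0]_{C_l}$. Second, $\Gamma_l$ and $[z^0]_{C_{l-1}}$ determine $\gamma^l$ to within $2^{-\beta_l(C)w}$, and hence $x_{c+\lfloor\beta_l(C)w\rfloor}$. Third, $(\ell^l,x_c,\Lambda)$ determines $\Gamma_l$, because moving $p$ along $\ell^l$ changes only $\gamma^l$. Consequently
\[ H\big([z^0]_{C_{l-1}}\,\big|\,[z^0]_{C_l},Y_0\big)\ge H\big(x_{c+\lfloor\beta_l(C)w\rfloor}\,\big|\,\ell^l,x_c,\Lambda\big)-o(w). \]
By \eqref{indep2}, \eqref{I1} and monotonicity in $k$, whp $\imath(x_{c+k}|\ell^l,x_c,\Lambda)\ge\sigma^l_jk-o(w)$ for all $k\le w$. Summing over $l$ proves the lemma.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{main}}
Fix $j<K$. Give the body $\widehat E(a_i,k/q)$, for $i\le j$ and $0<k<q$, the \emph{weight} $\min\{1,k/q+\sigma_{j-i}\}$ if $\sigma_{j-i}>0$, and the weight $0$ otherwise. Form a chain by starting from $B(2^{-w})$, adding these bodies in order of decreasing weight, and finally adding $B(1)$. Apply Lemma \ref{transport} at $c=c_j$, using Lemma \ref{joint} for the last step and Lemma \ref{local} for the others.

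To express the result, write $\dim C=m+\frac1w\log|C|$. For $0\le k<q$, let $V_{jq+k}$ be the sum of $B(2^{-w})$ and the bodies of weight at least $(k+1)/q$. Let $R_j$ be the sum of all the weighted bodies. Summation by parts gives
\[ \frac{\Delta(c_j)}w\ge\EE\Big[\frac1q\sum_{k<q}\dim V_{jq+k}+\sum_{l=1}^m\sigma^l_j\beta_l(R_j)\Big]-o(1). \]
Since $\beta_l(R_j)$ decreases in $j$, another summation by parts and \eqref{sums} yield, with $M=Kq$,
\begin{equation}\label{lower}
\frac1{Kw}\sum_{j<K}\Delta(c_j)\ge\EE\Big[\frac1M\sum_{c<M}\dim V_c+\frac sK\sum_{j<K}(m-\dim R_j)\Big]-O(\eta).
\end{equation}

We bound the bracket along an arbitrary sequence of values of $\Lambda$ satisfying Lemma \ref{subspaces}(i) at every $a_i$. Take limits along an ultrafilter, and identify sequences of bodies which contain each other after dilation by $2^{o(w)}$. This produces a lattice in which $\dim$ satisfies \eqref{modular}; to see this, replace two bodies by their John ellipsoids and diagonalise simultaneously. Note that $\dim\widehat E=\dim E$.

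Put $X_{iq+k}=\widehat E(a_i,(k+1)/q)$ for $0\le k<q$, recalling that $E(a_i,1)=\{0\}$. By Lemma \ref{subspaces}(i) and \eqref{sums},
\begin{equation}\label{Xsum}
\sum_{a<b}\dim X_a\ge ub-O(\eta)M,\qquad b\le M.
\end{equation}
Let
\[ S=\big\{jq+l:\ j<K,\ 0\le l<\lfloor q\min\{\sigma_j,\sigma_{j+1}\}\rfloor\big\}. \]
Then $X_a\subset V_c$ whenever $c<M$ and $c-a\in S+\{0,1\}$. Indeed, let $a=iq+k$ and $c=(i+j)q+k+l$, with $0\le l\le q\min\{\sigma_j,\sigma_{j+1}\}$ and $\sigma_j,\sigma_{j+1}>0$. If $k+l<q$, then $X_a$ has weight at least $(k+l+1)/q$ in block $i+j$. Otherwise $c$ has position at most $k$ in block $i+j+1$, where $X_a$ has weight at least $(k+1)/q$.

By \eqref{sums}, $|S\cap[0,b)|\ge sb-O(\eta)M$. Let $s'=s-\sqrt\eta$, and let $r\le M$ minimise $|S\cap[0,r)|-s'r$. Then $r=O(\sqrt\eta)M$, and the non-negative part of $S-r$ satisfies the hypothesis of Proposition \ref{mann} with $s'$ and $M'=M-r$. Put $U_a=V_{a+r}\cap\overline X_a$ for $a<M'$, and apply the proposition to the sequences $X_a+U^\circ_a$ and $U_a$. With $d_a=\dim U^\circ_a$, it gives
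\[ \sum_{c<M}\dim V_c\ge\sum_{a<M'}\big(\max\{\dim X_a,d_a\}-sd_a\big)+s\sum_{a<M}\dim\overline X_a-O(\sqrt\eta)M. \]

The sequence $d_a$ is non-decreasing. Since $\dim X_a$ is an integer, the first sum on the right is the average, over $\theta\in[0,1)$, of the same sum with $\lfloor d_a+\theta\rfloor$ in place of $d_a$. So in bounding it we may assume that the $d_a$ are integers. Let $d_a\le\lfloor u\rfloor$ exactly for $a<b$. By \eqref{Xsum}, the terms with $a<b$ sum to at least $(u-s\lfloor u\rfloor)b-O(\eta)M$. Every later term is at least $(1-s)(\lfloor u\rfloor+1)$. Observe that
\[ \min\{u-s\lfloor u\rfloor,\ (1-s)(\lfloor u\rfloor+1)\}=\Phi(s,u)-ns. \]
Finally, $\overline X_a\supset R_{j-1}$ for $a\ge jq$. Hence the bracket in \eqref{lower} is at least $\Phi(s,u)-ns+ms-O(\sqrt\eta)$. Comparing with \eqref{upper} and letting $\eta\to0$ proves the first assertion of Theorem \ref{main}.

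Under the additional hypotheses, Lemma \ref{subspaces}(ii) holds with $E=\R^m$ and $\varphi=u/m$. Indeed, whp the $2^{-k}$-cube containing $v$ has conditional mass at least $2^{-uk-o(w)}$ given $p$. Its intersection with $G(2^{-k'})$ lies in a convex set of volume $\lesssim2^{-mk-(m-\dim G)(k'-k)}$, and \eqref{rich} follows. No other property of $E$ was used in Lemma \ref{local}, apart from its being a function of $\Lambda$. By \eqref{sums}, there is $j_0=O(\sqrt\eta)K$ with $\sigma_{j_0}\ge s-\sqrt\eta$. For $j\ge j_0$, Lemmas \ref{transport} and \ref{local}, applied at $(a_{j-j_0},r_{j_0})$ with $C=B(2^{-w})$, give
\[ \Delta(c_j)\ge\big(m\min\{1,u/m+s-\sqrt\eta\}-o(1)\big)w. \]
Now \eqref{upper} gives the second assertion. \qed

\section{A sumset inequality in lattices}\label{secMann}

Here we prove Proposition \ref{mann}. Operations on sequences are termwise, and $\|X\|=\sum_{0\le a<M}\dim X_a$. Terms with negative index are $0$, and terms with index at least $M$ are the greatest element. By \eqref{modular}, $\dim(A+B)-\dim B$ decreases as $B$ grows, and $\dim A-\dim(A\cap B)$ increases as $A$ grows.

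\begin{lemma}\label{abel}
Suppose that $X_a\subset V_{a+r}$ for $r\in S$, and let $Y$ be a non-decreasing sequence.
\begin{itemize}
\item[(i)] If $Y\subset\overline X$, then $\|V+Y\|-\|Y\|\ge s(\|\overline X\|-\|Y\|)$.
\item[(ii)] If $Y\supset V^\circ$, then $\|Y\|-\|X\cap Y\|\ge s(\|Y\|-\|V^\circ\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $a\le c$, let $f(a,c)=\dim(\overline X_a+Y_c)-\dim(\overline X_{a-1}+Y_c)$. Add the elements $X_a$ with $c-a\in S$ to $Y_c$, in increasing order of $a$. This shows
\[ \dim(V_c+Y_c)-\dim Y_c\ge\sum_{a\,:\,c-a\in S}f(a,c). \]
Since $f(a,c)$ is non-negative and non-increasing in $c$, summation by parts gives $\sum_{c\,:\,c-a\in S}f(a,c)\ge s\sum_{c\ge a}f(a,c)$, both sums being over $c<M$. Finally $\sum_{a\le c}f(a,c)=\dim\overline X_c-\dim Y_c$.

(ii) This is (i) in the opposite lattice, with the order of the indices reversed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mann}]
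For a pair $(X,V)$ satisfying the hypothesis, put
\[ D=\|\overline X\|-\|\overline X\cap V^\circ\|=\|\overline X+V^\circ\|-\|V^\circ\|,\qquad\Psi=\|V\|-\|X\|-sD. \]
We must show that $\Psi\ge0$. Define $X^+_a=X_a+X_{a-1}$ and $X^-_a=X_a\cap X_{a+1}$, and define $V^\pm$ likewise. By \eqref{modular},
\[ \|X^\pm\|=\|X\|\pm\kappa,\qquad\kappa:=\sum_a\big(\dim X_a-\dim(X_a\cap X_{a+1})\big), \]
and similarly $\|V^+\|+\|V^-\|=2\|V\|$.

Let $Y^-=\overline{X^-}$ and $Y^+=(V^+)^\circ$. The two pairs
\[ (X^-,\,V^-\cap Y^-)\qquad\text{and}\qquad(X^++Y^+,\,V^+) \]
again satisfy the hypothesis. Call their quantities $D_\mp$ and $\Psi_\mp$.

For the first pair, $D_-\ge D-(\|\overline X\|-\|Y^-\|)$. Since $X_a\subset V^-_{a+r}$ for $r\in S$, Lemma \ref{abel}(i) gives $\|V^-\|-\|V^-\cap Y^-\|\ge s(\|\overline X\|-\|Y^-\|)$. Hence $\Psi_-\le\|V^-\|-\|X^-\|-sD$.

For the second, $D_+\ge D-(\|Y^+\|-\|V^\circ\|)$. Since $X^+_a\subset V_{a+r}$ for $r\in S$, Lemma \ref{abel}(ii) gives $\|X^++Y^+\|-\|X^+\|\ge s(\|Y^+\|-\|V^\circ\|)$. Hence $\Psi_+\le\|V^+\|-\|X^+\|-sD$.

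So $\Psi_++\Psi_-\le2\Psi$, while the average of $\|X\|^2$ over the two new pairs exceeds the old value by at least $\kappa^2$. Choose a pair which minimises $\Psi-\epsilon\|X\|^2$ up to $\epsilon^3$. For this pair $\kappa\le\epsilon$. By induction on $c$, we have $\dim\overline X_c-\dim X_c\le\kappa$. Since $0\in S$, also $X_c\subset V_c$. Therefore $\dim\overline X_a-\dim(\overline X_a\cap V_a^\circ)\le M\kappa$, and $\Psi\ge-M^2\epsilon$. It follows that every pair has $\Psi\ge-O(\epsilon)$, and $\epsilon$ was arbitrary.
\end{proof}

\section{A sum-product theorem for approximate groups}\label{secK}

It remains to prove Proposition \ref{kneser}. In this section, limits as $w\to\infty$ are taken along a non-principal ultrafilter. Subspaces may depend on $w$, whereas intervals $J\subset[0,1]$ are fixed and have positive length.

\subsection{Approximate groups}
A \emph{group} in $\R^k$ will mean a sequence of symmetric compact sets $U$ such that $B(2^{-w})\subset U\subset B(2^{o(w)})$ and $U+U$ is covered by $2^{o(w)}$ translates of $U$. Its dimension is $d(U)=\lim\frac1w\log|U|_{2^{-w}}$. Write $U\preceq V$ if $U$ is covered by $2^{o(w)}$ translates of $V$, and $U\sim V$ if also $V\preceq U$. Let $2U=U+U$. For a subspace $G$ and an interval $J=[\beta,\beta']$, define
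\[ U\wedge G=2U\cap G,\qquad U/G=\pi_G(U),\qquad U_J=2^{\beta w}\big(2U\cap B(2^{-\beta w})\big)+B(2^{-|J|w}). \]
These are groups, the last one with $|J|w$ in place of $w$. The following facts are standard consequences of Ruzsa's covering lemma \cite[Chapter 2]{TV}. The three operations respect $\preceq$. Iterating the last one gives, up to $\sim$, the operation for a subinterval. If $U\preceq V$ and $d(U)=d(V)$, then $U\sim V$. Finally,
\[ d(U)=d(U\wedge G)+d(U/G),\qquad d(U)=\sum_J|J|\,d(U_J) \]
for any partition of $[0,1]$ into intervals. Underlying the last two identities is the fact that no ball, and no fibre of a projection, contains more than $2^{o(w)}$ times its average share of $U$.

From the definitions, $(U\wedge G)_J\preceq U_J\wedge G$ and $U_J/G\preceq(U/G)_J$. Consequently
\begin{equation}\label{subadd}
d(U\wedge G)\le\sum_J|J|\,d(U_J\wedge G).
\end{equation}
Moreover, if $d(U_J)$ and $d(U_J\wedge G)$ do not depend on $J$, comparing dimensions gives
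\begin{equation}\label{split}
(U\wedge G)_J\sim U_J\wedge G,\qquad(U/G)_J\sim U_J/G.
\end{equation}

Fix $0<\sigma\le1$. A \emph{pair of rank $k$} consists of groups $U,V\subset\R^k$, together with a $\sigma$-Frostman probability measure $\nu$ such that $|\tau|\ge2^{-o(w)}$ and $\tau U\preceq V$, uniformly for $\tau\in\spt\nu$. Applying any of the three operations to both $U$ and $V$ gives another pair.

A \emph{limit} of a sequence of pairs, possibly with marked subspaces, is a diagonal sequence. We choose it so far out that all errors $o(w)$ remain $o(w)$, and that the dimensions under discussion, and the inequalities between them, pass to the limit. It suffices to arrange this for rational $J$. An inequality valid for every sequence of subspaces holds uniformly in the subspace, so it also passes to the limit.

Call a class \emph{closed} if it is closed under limits and under $(U,V)\mapsto(U_J,V_J)$. We will use the following principle repeatedly.
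\begin{itemize}
\item[($*$)] Let $f$ be a linear combination of $d(U)$ and $d(V)$, or let $f$ be $d(U\wedge G)$ or $d(V\wedge G)$ for a marked subspace $G$. In a non-empty closed class, the members maximising $f$ form a non-empty closed class.
\end{itemize}
Indeed, the maximum is attained by a limit, and by \eqref{subadd} a maximiser remains one on every interval $J$.

\subsection{Special lines and hyperplanes}

\begin{lemma}\label{special}
Let $(U,V)$ be a pair of rank $k$.
\begin{itemize}
\item[(i)] If $d(U_{[0,\epsilon]})>0$ for all $\epsilon>0$, then $d(V\wedge L)\ge\sigma$ for some line $L$.
\item[(ii)] If $d(V_{[1-\epsilon,1]})<k$ for all $\epsilon>0$, then $d(U/H)\le1-\sigma$ for some hyperplane $H$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $\tau\in\spt\nu$ we have $|2U\cap\tau^{-1}(2V)|\ge2^{-o(w)}|U|$. By Fubini's theorem, the vectors $e\in2U$ with $\nu\{\tau:\tau e\in2V\}\ge2^{-o(w)}$ have measure at least $2^{-o(w)}|U|$. By hypothesis they do not all lie in $B(2^{-\epsilon w})$, for any fixed $\epsilon$. So one of them has $|e|\ge2^{-o(w)}$, and we take $L=\R e$.

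(ii) Let $f$ be $1_V/|V|$, convolved with a smooth probability density at scale $2^{-w}$, and let $\psi=1_U/|U|$. Since $|2V+\tau U|\le2^{o(w)}|V|$, Cauchy--Schwarz and Plancherel give
\[ \iint|\hat f(\omega)|^2|\hat\psi(\tau\omega)|^2\,d\nu(\tau)\,d\omega\ge2^{-o(w)}/|V|,\qquad\int|\hat f|^2\le1/|V|. \]
The frequencies $|\omega|\ge2^{(1+\epsilon)w}$ contribute negligibly. Those with $|\omega|\le R=2^{(1-\epsilon)w}$ contribute at most $2^{o(w)}/|V+B(1/R)|$, as one sees by smoothing $f$ at scale $1/R$. By hypothesis, this is exponentially smaller than $1/|V|$. Hence some $\omega$ with $|\omega|=2^{w+o(w)}$ has $\int|\hat\psi(\tau\omega)|^2d\nu\ge2^{-o(w)}$.

As $\hat\psi$ is $2^{o(w)}$-Lipschitz and $\nu$ is $\sigma$-Frostman, the integral of $|\hat\psi|^2$ along $\R\omega$ is at least $2^{\sigma w-o(w)}$. This integral is the squared $L^2$ norm of the projection of $\psi$ to $\R\omega$, so it is at most $2^{o(w)}/|U/H|$, where $H=\omega^\perp$. Thus $d(U/H)\le1-\sigma$.
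\end{proof}

Consider the following two conditions, each required for all $J$ and $G$:
\begin{itemize}
\item[(U)] $d(U_J\wedge G)\le(1-\sigma)\dim G$;
\item[(V)] $d(V_J/G)\ge\sigma(k-\dim G)$.
\end{itemize}
Condition (U) is inherited by the \emph{subpair} $(U\wedge G,V\wedge G)$, and (V) is inherited by the \emph{quotient} $(U/G,V/G)$.

\begin{lemma}\label{criteria}
If $d(V_J\wedge L)<1$ for all $J$ and all lines $L$, then (U) holds. If $d(U_J/H)>0$ for all $J$ and all hyperplanes $H$, then (V) holds.
\end{lemma}

\begin{proof}
In the first case, Lemma \ref{special}(ii) applies to $(U_J\wedge G,V_J\wedge G)$ for any $G\ne\{0\}$. It gives a hyperplane $H$ of $G$ with $d(U_J\wedge G)\le d(U_J\wedge H)+1-\sigma$, and we induct on $\dim G$. In the second case, Lemma \ref{special}(i) applies to $(U_J/G,V_J/G)$ for any $G\ne\R^k$. It gives $G'\supset G$, of one more dimension, with $d(V_J/G)\ge d(V_J/G')+\sigma$, and we induct on the codimension.
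\end{proof}

\subsection{Induction on the rank}

\begin{lemma}\label{growth}
A pair of rank $k$ satisfying (U) and (V) has $d(V)\ge d(U)+\sigma k$.
\end{lemma}

\begin{proof}
Suppose that $k$ is the least rank in which this fails. The pairs of rank $k$ satisfying (U) and (V) form a closed class. By ($*$), maximising first $d(U)-d(V)$ and then $d(U)$ gives a closed class $\calC$ on which $d(U)=a$ and $d(V)=b$ are constant, with $0\le b-a<\sigma k$. Conditions (U) and (V) force $a>0$ and $b<k$.

If $k=1$, a $2^{-w}$-net in $U$ is a $(2^{-w},a,2^{o(w)})$-set, because $d(U_J)=a$ for all $J$. After rescaling by factors $2^{o(w)}$, the relation $\tau U\preceq V$ contradicts Theorem \ref{ABC}. So $k\ge2$.

\emph{Step 1: $b\ge k-1+\sigma$.} Let $j$ be the largest dimension of a subspace $G$ such that $d(V\wedge G)\ge\dim G-(1-\sigma)$ for some pair in $\calC$. By Lemma \ref{special}(i), $j\ge1$. Suppose $j<k$. Among pairs in $\calC$ with a marked $j$-dimensional subspace $G$, maximise first $d(V\wedge G)$ and then $d(U\wedge G)$. By ($*$), \eqref{split} then holds for both $U$ and $V$.

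The subpair in $G$ satisfies (V), because every quotient of $(V\wedge G)_J$ of rank $i\ge1$ has dimension at least $i-(1-\sigma)\ge\sigma i$. The quotient by $G$ satisfies (U) by Lemma \ref{criteria}. Indeed, a line $L\subset G^\perp$ with $d((V_J/G)\wedge L)=1$ would give $d(V_J\wedge(G+L))=d(V\wedge G)+1$, against the choice of $j$. So both pairs satisfy (U) and (V). Adding the inequalities in ranks $j$ and $k-j$ gives $b-a\ge\sigma k$, a contradiction. Thus $j=k$.

\emph{Step 2: $a\le1-\sigma$.} Now let $j$ be the least dimension of a subspace $G$ such that $d(U/G)\le1-\sigma$ for some pair in $\calC$. By Lemma \ref{special}(ii), $j<k$. Suppose $j>0$. Maximise first $d(U\wedge G)$ and then $d(V\wedge G)$, so that \eqref{split} holds again.

The quotient by $G$ satisfies (U), since $d((U/G)_J)\le1-\sigma$. The subpair satisfies (V) by Lemma \ref{criteria}. Indeed, a hyperplane $H$ of $G$ with $d((U_J\wedge G)/H)=0$ would give $d(U_J/H)\le1-\sigma$, against the choice of $j$. We reach the same contradiction, so $j=0$.

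The two steps give $b-a\ge k-2+2\sigma\ge\sigma k$, which is again a contradiction.
\end{proof}

Say that a group $U\subset\R^k$ is \emph{$\varphi$-rich} if $d(U_J/G)\ge\varphi(k-\dim G)$ for all $J$ and $G$. This property passes to $U_J$, to quotients and to limits.

\begin{lemma}\label{alphabeta}
Let $(U,V)$ be a pair in which $U$ is $\varphi$-rich, $\varphi>0$, and let $\lambda=\min\{1,\varphi+\sigma\}$. If $B(2^{-w})\subset C\subset B(1)$ is symmetric and convex, then at least $2^{-o(w)}|C|^{-\lambda}$ translates of $C$ are needed to cover $V$.
\end{lemma}

\begin{proof}
First we show $d(V)\ge\lambda k$. By ($*$), it suffices to treat the closed class of such pairs on which $d(V)$ is minimal. In this class choose a pair and a subspace $G$ with $d(V\wedge G)=\dim G$, with $j=\dim G$ as large as possible. Then \eqref{split} holds for $V$. If $j<k$, the quotient by $G$ satisfies (U) and (V), by Lemma \ref{criteria}, the choice of $j$, and richness. Lemma \ref{growth} gives
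\[ d(V)\ge j+(\varphi+\sigma)(k-j)\ge\lambda k. \]
Applying this to every $(U_J/G,V_J/G)$ shows that the original $V$ is $\lambda$-rich.

We may assume that $C$ is an ellipsoid with semi-axes $2^{-\beta_iw}$, where $0=\beta_0\le\beta_1\le\dots\le\beta_k\le1$ are constants. Let $G_i$ be spanned by the $i-1$ longest axes. By richness on $[\beta_{i-1},\beta_i]$, there are sets $F_i\subset2V\cap B(2^{-\beta_{i-1}w})$ with
\[ |F_i|\ge2^{\lambda(k-i+1)(\beta_i-\beta_{i-1})w-o(w)}, \]
whose points have $10k\,2^{-\beta_iw}$-separated projections to $G_i^\perp$. No two of the sums $f_1+\dots+f_k$, $f_i\in F_i$, lie in one translate of $C$: project to $G_i^\perp$, where $i$ is the first index at which they differ. There are at least $2^{-o(w)}|C|^{-\lambda}$ such sums, and they are covered by $2^{o(w)}$ translates of $V$.
\end{proof}

\subsection{Proof of Proposition \ref{kneser}}
We use the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35]{TV}. Recall that $H$ is an $M$-approximate group if it is symmetric, contains $0$, and $H+H$ is covered by $M$ translates of $H$.

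\begin{thm}\label{BSG}
Let $\epsilon>0$, $0<\gamma\le1$ and $L\ge10$. Let $A,D$ be non-empty finite subsets of an abelian group with $|A|\le L|D|$. Assume that $a+h=a'+h'$ has at least $2\gamma|A||D|^2$ solutions with $a,a'\in A$ and $h,h'\in D$. Then, with $M=O_\epsilon(\gamma^{-O_\epsilon(1)}L^\epsilon)$, there are an $M$-approximate group $H$, a set $X$ and a point $x$ such that
\[ |X||H|\le M|A|,\qquad|A\cap(X+H)|\ge|A|/M,\qquad|D\cap(x+H)|\ge|D|/M. \]
\end{thm}

Assume the hypotheses of Proposition \ref{kneser}, with $E\ne\{0\}$. Below, \emph{large} means at least $2^{-o(w)}$, and triples $(\tau,\xi,\xi')$ are measured by $\nu\times\mu\times\mu$.

\emph{Finding $V$.} Apply Cauchy--Schwarz to the map $(z,\xi)\mapsto z+\tau\xi$, using $|A_\tau|\le2^{o(w)}|A|$. For a large set of triples, $\tau(\xi-\xi')$ is then within $O(2^{-w})$ of a grid point $h$ with $|A\cap(A+h)|\ge2^{-o(w)}|A|$. Push the measure of these triples forward to the points $h$, and let $D$ be a dyadic level set of large mass. By Cauchy--Schwarz again, Theorem \ref{BSG} applies with $\gamma$ large and $L=2^{O(w)}$. Letting $\epsilon\to0$ slowly, we get $M=2^{o(w)}$.

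Thus $A$ has large density in a translate of $H$, and $\tau(\xi-\xi')$ is within $O(2^{-w})$ of $x+H$ for a large set of triples. One more use of Cauchy--Schwarz, with $\tau$ and $\xi'$ fixed, replaces $x+H$ by $H+H$. Let $V_0$ be the part of $H+H$ lying in $B(O(1))$ and within $O(2^{-w})$ of $E$. This is a $2^{o(w)}$-approximate group. Since $|H+V_0|\le2^{o(w)}|H|$, averaging shows that $A$ has large density in a translate of $V_0$. Projecting $V_0$ to $E$ and thickening by $O(2^{-w})$ gives a group $V\subset E$ such that $\tau(\xi-\xi')\in V$ for a large set of triples. Here and below, $\xi-\xi'$ is identified with its projection to $E$.

\emph{Finding $U$.} Consider the groups $U\subset E$ for which
\[ \{(\tau,\xi,\xi'):\ \xi-\xi'\in U,\ \tau(\xi-\xi')\in V\} \]
is large. A ball is one such group. By a diagonal argument, we can choose $U$ among them with $d(U)$ minimal. By Cauchy--Schwarz in $\tau$, the group $2U\cap\tau^{-1}(2V)$ has the same property for a set of $\tau$ of large $\nu$-measure. Since $\nu$ is Frostman, we may assume $|\tau|\ge2^{-o(w)}$ on this set. By minimality, these groups have the same dimension as $U$, and so $\tau U\preceq V$ uniformly on this set. Restricting and normalising $\nu$ makes $(U,V)$ a pair.

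Some translate of $U$, thickened by $O(2^{-w})$, has large $\mu$-measure. So for every dyadic $J=[\beta,\beta']$, there is a cube $Q$ of side $2^{-\beta w}$ with $\mu_0(Q)>0$ in which this translate has $\mu$-measure at least $2^{-o(w)}\mu_0(Q)$. By \eqref{rich}, $d(U_J/G)\ge\varphi(\dim E-\dim G)$ for every $G\subset E$. By \eqref{subadd} this extends to all $J$, so $U$ is $\varphi$-rich.

\emph{Conclusion.} Apply Lemma \ref{alphabeta} in $E$ to $C\cap E\cap B(1)$, whose volume in $E$ is comparable to $|C|/|C+\widehat E|$. It shows that $V_0$ meets at least $2^{-o(w)}(|C+\widehat E|/|C|)^{\min\{1,\varphi+\sigma\}}$ different $C$-cells. Since $V_0$ is an approximate group, the same is true of any subset of large density in a translate of $V_0$. In particular it is true of a subset of $A$ lying in such a translate. That translate meets only $O(1)$ cells of $C+\widehat E$, and the proposition follows. \qed

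\end{document}
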